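\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sps}{\Sigma^{[k]}\Pi\Sigma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Deterministic Factorization of Depth-3 Circuits\\ with Bounded Top Fan-in}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $k$, we give a deterministic polynomial-time black-box algorithm that completely factors rational polynomials computed by $\sps$ circuits. The best previous deterministic algorithm took subexponential time.

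The algorithm rests on a Bertini theorem with an explicit genericity condition. A sum of $k$ products of linear forms keeps its factorization pattern, including multiplicities, on every subspace of dimension $2^{O(k)}$ that is transversal to those linear forms.

The proof counts irreducible factors using a Lefschetz theorem for the fibers of a map to a torus. It controls their multiplicities by degenerating to boundedly many variables, where a Sylvester--Gallai theorem applies.
\end{abstract}

\section{Introduction}

Polynomial factorization asks for the irreducible factors of a multivariate polynomial, together with their multiplicities. Kaltofen \cite{Kal89} solved this problem in randomized polynomial time for polynomials given by algebraic circuits, and Kaltofen and Trager \cite{KT90} did so for polynomials given by a black box. Randomness enters through Bertini's theorem. The input is restricted to a random plane, on which distinct irreducible factors are likely to remain distinct and irreducible. The restriction is then factored, and its factors are lifted.

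Removing the randomness is closely tied to Polynomial Identity Testing (PIT). Shpilka and Volkovich \cite{SV10} observed that factorization is at least as hard as PIT, and Kopparty, Saraf, and Shpilka \cite{KSS15} proved the converse for general circuits. Their reduction, however, produces complicated PIT instances even from simple inputs. This leaves a well-known problem \cite{KSS15,FS15,BSV20}: to derandomize factorization for the restricted classes for which PIT has already been derandomized.

\paragraph{Depth-3 circuits.}
One of the most basic such classes is $\sps$, the class of depth-3 circuits with top fan-in at most $k$. A circuit in this class computes a sum of at most $k$ products of polynomials of degree at most one. Its \emph{formal degree} is the largest number of factors in a product. For constant $k$, we show that these circuits can be factored in deterministic polynomial time over $\QQ$.

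\subsection{Previous Work}

\paragraph{Identity testing.}
Dvir and Shpilka \cite{DS07} gave a quasipolynomial-time identity test for $\sps$ circuits. Kayal and Saxena \cite{KS07} obtained polynomial time in the white-box setting. In the black-box setting, polynomial time was achieved over $\QQ$ by Kayal and Saraf \cite{KS09}, using Sylvester--Gallai theorems, and over all fields by Saxena and Seshadhri \cite{SS12}; see also \cite{SS13}. These black-box tests restrict the circuit to subspaces of bounded dimension and show that it stays nonzero.

\paragraph{Factorization.}
Bhargava, Saraf, and Volkovich \cite{BSV20} factor sparse polynomials of bounded individual degree in deterministic quasipolynomial time. For sparse polynomials and constant-depth circuits, the algorithms of \cite{KRS24,DST24} find the factors of constant degree.

The closest work to ours is that of Bhattacharjee, Kumar, Ramanathan, Saptharishi, and Saraf \cite{BKRSS25}. They completely factor constant-depth circuits over $\QQ$ in deterministic time $\exp(O(n^{\varepsilon}))$, for any $\varepsilon>0$, by reducing to $n^{\varepsilon}$ variables while preserving the factorization pattern. Subsequent work \cite{BKRRSS25,BKRRSS26} reduces factorization of constant-depth circuits to PIT. These reductions do not stay within $\sps$, so the polynomial-time tests above cannot be used in them. To our knowledge, subexponential time was the best deterministic bound for completely factoring $\sps$ circuits.

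\subsection{Our Results}

We first state the geometric version of our result. An \emph{arrangement} is a nonempty finite set $\cA$ of nonzero, pairwise non-proportional linear forms on $\CC^n$. A linear subspace $L\subseteq\CC^n$ of dimension $m$ is \emph{transversal} to $\cA$ if every set of at most $m$ linearly independent members of $\cA$ remains independent on $L$. Define
\[
R_k=4^k+k^3\qquad\text{and}\qquad m_k=2k(R_k+1).
\]

\begin{theorem}[Main theorem, geometric version]\label{thm:geom}
Let $F=U_1+\dots+U_k\neq0$, where each $U_a$ is a nonzero scalar times a product of $d\geq1$ members of an arrangement $\cA$, repetitions allowed. Let $L$ be a subspace of dimension $m\geq m_k$ transversal to $\cA$. Then $L$ \emph{preserves the factorization pattern} of $F$ over $\CC$. That is, every irreducible factor of $F$ restricts to an irreducible polynomial on $L$, and non-proportional irreducible factors have non-proportional restrictions.
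\end{theorem}

The hypothesis on $L$ involves only the linear forms of the circuit, at most $m$ at a time. It is therefore easy to satisfy deterministically.

We say that $F\in\QQ[X_1,\dots,X_n]$ has \emph{coefficient size} $b$ if its coefficients can be written with $b$-bit numerators over a common $b$-bit denominator.

\begin{theorem}[Main theorem, algorithmic version]\label{thm:alg}
Let $n,d\geq2$. Let $F\in\QQ[X_1,\dots,X_n]$ be a nonzero polynomial of coefficient size $b$ that is computed by a $\sps$ circuit over $\CC$ of formal degree at most $d$. Given $n,d,k$ and an evaluation oracle for $F$, one can find all irreducible factors of $F$ over $\QQ$, with their multiplicities, in deterministic time $(nd)^{2^{O(k)}}b^{O(1)}$.

Each factor is output as a division-free circuit of size $(nd)^{O(1)}$ with oracle gates for $F$. In particular, if $F$ is given by a circuit over $\QQ$, then its factors are output as ordinary circuits.
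\end{theorem}

No assumption is made on the degrees or multiplicities of the factors. The output circuits need not have depth three.

\begin{corollary}\label{cor:gcd}
For constant $k$, given oracles for $F_1$ and $F_2$ as in Theorem~\ref{thm:alg}, one can decide whether $F_1$ divides $F_2$, and compute an oracle circuit for $\gcd(F_1,F_2)$, in deterministic polynomial time.
\end{corollary}

\subsection{Proof Overview}

For $k=1$, Theorem~\ref{thm:geom} only says that non-proportional members of $\cA$ remain so on $L$. Already for $k=2$, there can be repeated factors that are not visible in the circuit. For example,
\[
\prod_{i=1}^s(X_i^e-Y^e)-\prod_{i=1}^sX_i^e
\]
is a difference of two products of linear forms, and it is divisible by $Y^e$ although $Y$ is not one of those forms. We must show that restriction neither splits a factor nor increases such a multiplicity. This takes three steps.

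\paragraph{Linear factors.}
The multiplicity of a linear factor has a certificate involving $O(k)$ linear forms, and $L$ preserves this certificate. This step follows the Chinese remaindering method of \cite{KS07,SS12,SS13}.

\paragraph{Repeated nonlinear factors.}
Let $M$ be the complement of the hyperplanes of $\cA$. Up to a unit on $M$, we write $F=G\circ\psi$, where $\psi$ maps $M$ to a torus of bounded dimension. The coordinates of $\psi$ are a few linear forms and a few ratios of products, chosen so that every nontrivial monomial in these ratios involves many independent forms. We prove that $\psi$ is then a submersion at a general point of every nonlinear irreducible hypersurface defined by a homogeneous polynomial, and likewise on $L$. So all repetition among nonlinear factors comes from $G$, which restriction does not change.

To prove this, suppose that $\psi$ degenerates along such a hypersurface. The minors of the logarithmic Jacobian are sums of reciprocals of boundedly many forms. Using this, we show that the hypersurface has a nonlinear limit in boundedly many variables. A Sylvester--Gallai theorem then supplies further variables that do not interact with one another. Each of them imposes its own equation, and these are too many equations for a hypersurface.

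\paragraph{Counting factors.}
It remains to show that $F$ and $F|_L$ have equally many distinct factors. The Lefschetz theorem compares $M$ with $M\cap L$ for every local system. It does not apply directly to the zero set of $F$, to which $L$ need not be transverse. However, local systems of rank one detect constructible sheaves on a torus, as in the Mellin transform of Gabber and Loeser \cite{GL96}. This transfers the comparison to every fiber of $\psi$, including the singular ones.

\paragraph{The role of the assumptions.}
Characteristic zero is needed for the Sylvester--Gallai theorem, and we do not treat finite fields. There is also an obstacle to replacing linear forms by polynomials of arbitrary bounded degree. If $Q_1,\dots,Q_s$ have degree $\delta$ and $Y$ is a new variable, then
$\prod_i(1-Y^eQ_i^e)-1$
is a difference of two products of polynomials of degree at most $\delta+1$. The factor $Y$ has multiplicity exactly $e$ if and only if $\sum_iQ_i^e\neq0$. So preserving multiplicities in that model requires hitting sums of powers of degree-$\delta$ polynomials. For $\delta\geq2$ these have quasipolynomial-size hitting sets \cite{For15}, and we know of none of polynomial size in characteristic zero.

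\paragraph{Organization of this paper.}
Section~\ref{sec:prelim} fixes notation and states the results we use. Sections~\ref{sec:linear}, \ref{sec:nonlinear}, and~\ref{sec:count} carry out the three steps and are independent of one another. Section~\ref{sec:main} combines them and gives the algorithm.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$ until Section~\ref{sec:algorithm}. The zero set of a polynomial $P$ is $Z(P)$. Irreducible factors are counted up to scalars, and $\ord_y$ denotes the order of vanishing along a linear form $y$. A polynomial is \emph{nonlinear} if its degree is at least two.

Let $E$ be the space of linear forms on $\CC^n$. For a subspace $V\subseteq E$, write $\CC[V]$ for the subring it generates, $(V)$ for the ideal it generates, and $V^\perp\subseteq\CC^n$ for its common zero set. The \emph{rank modulo $V$} of a set of forms is the dimension of its span in $E/V$.

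A \emph{flat} of an arrangement $\cA$ is a subspace of $E$ spanned by members of $\cA$. Let
\[
M=\{x\in\CC^n:\ell(x)\neq0\text{ for all }\ell\in\cA\}.
\]
A bar denotes restriction to $L$. Thus $L$ is transversal exactly when restriction is injective on every flat of dimension at most $\dim L$. If so, and $\dim L\geq2$, then $\bar\cA$ is an arrangement on $L$.

\subsection{Initial Forms}

Let $V\subseteq E$ be a subspace with a complement $V^c$. Given a nonzero rational function $P$, multiply the variables in $V$ by $\varepsilon$, fix those in $V^c$, and expand the result as
\[
\varepsilon^{\nu_V(P)}\cdot\ini_VP+(\text{higher powers of }\varepsilon),\qquad \ini_VP\neq0.
\]
After identifying $V^c$ with $E/V$, this does not depend on the complement. On products, $\nu_V$ is additive and $\ini_V$ is multiplicative. For a linear form $\ell$, we have $\ini_V\ell=\ell$ if $\ell\in V$, and $\ini_V\ell\in V^c$ otherwise. A polynomial $P$ lies in $(V)$ if and only if $\nu_V(P)>0$.

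When $V\subseteq V'$, we use coordinates in which $V$, $V'$, and their complements are all spanned by variables.

\subsection{Results from the Literature}

The first result extends Kelly's theorem \cite{Kel86}. Similar bounds were proved earlier in \cite{BDWY13,DSW14}.

\begin{theorem}[Geelen--Kroeker \cite{GK22}]\label{thm:sg}
Let $t\geq2$, and let $S$ be a finite subset of a complex vector space whose span has dimension at least $4^{t-1}$. Then there are linearly independent $y_1,\dots,y_t\in S$ such that every member of $S$ in their span is a scalar multiple of some $y_i$.
\end{theorem}

\begin{theorem}[Lefschetz theorem \cite{HL73,GM88}]\label{thm:lef}
Let $L$ be transversal to $\cA$, of dimension $m\geq2$. Then $H_q(M,M\cap L;\cL)=0$ for every local system $\cL$ on $M$ and every $q\leq m-1$.
\end{theorem}

The usual statement is that the projective pair $(M/\CC^*,(M\cap L)/\CC^*)$ is $(m-1)$-connected when $\mathbb{P}(L)$ is transverse to a Whitney stratification; see also \cite[Chapter~1, \S6]{Dim92}. The intersections of the hyperplanes give such a stratification, and transversality to it is our condition on $L$. The form above follows because $M\cong(M/\CC^*)\times\CC^*$.

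\begin{theorem}[\cite{Len84,Kal85}]\label{thm:dense}
A polynomial in $\QQ[Y_1,\dots,Y_m]$ of degree $d$ and coefficient size $b$, given by its coefficients, can be factored over $\QQ$ in deterministic time polynomial in $(d+1)^m$ and $b$.
\end{theorem}

\section{Linear Factors}\label{sec:linear}

In this section, $F=U_1+\dots+U_k$ is as in Theorem~\ref{thm:geom}.

\begin{definition}
For a subspace $V\subseteq E$, a \emph{$V$-ideal} is an ideal $I$ of $\CC[E]$ generated by a proper homogeneous ideal $I_0$ of $\CC[V]$ that contains a power of every element of $V$.
\end{definition}

The ring $\CC[E]/I$ is a polynomial ring over $\CC[V]/I_0$ in any basis of any complement of $V$. So $I\cap\CC[V]=I_0$, and every linear form outside $V$ is a nonzerodivisor modulo $I$.

The next lemma is a form of the certificate of Saxena and Seshadhri \cite{SS13,SS12}, which builds on \cite{KS07}. We include its short proof.

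\begin{lemma}\label{lem:cert}
Let $I$ be a $V$-ideal with $F\notin I$. Then there are a subspace $V'$, spanned by $V$ and at most $k-1$ members of $\cA$, and a $V'$-ideal $J\supseteq I$ such that $F\equiv cU_a\not\equiv0\pmod J$ for some $a$ and some $c\in\CC^*$.
\end{lemma}

\begin{proof}
We use induction on $k$. If $F\in I+(U_k)$, as is always the case for $k=1$, then comparing degrees gives $F\equiv cU_k\pmod I$. Take $J=I$.

Otherwise, write $U_k=g_0g_1\cdots g_t$. Here $g_0$ collects the scalar and the factors in $V$, and $g_j$ for $j\geq1$ collects the factors $\ell\notin V$ with a given value $V_j$ of $V+\CC\ell$. Then $I+(g_j)$ is a $V_j$-ideal for $j\geq1$, and $I+(g_0)$ is a $V$-ideal or the unit ideal. In each case $g_{j+1}\cdots g_t$ is a nonzerodivisor modulo $I+(g_j)$, so
\[
\bigl(I+(g_j)\bigr)\cap\bigl(I+(g_{j+1}\cdots g_t)\bigr)=I+(g_j\cdots g_t).
\]
Hence $\bigcap_j(I+(g_j))=I+(U_k)$, and $F\notin I+(g_j)$ for some $j$. Apply the induction hypothesis to $F-U_k$ and this ideal.
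\end{proof}

\begin{lemma}\label{lem:span}
Every linear factor $y$ of $F$ lies in a flat of dimension at most $k$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cert} with $V=0$ and $I=0$. Write $U_a=gh$, where $h$ is the product of the factors outside $V'$. Then $g\in\CC[V']\setminus J$.

Suppose $y\notin V'+\CC\ell$ for every $\ell\in\cA$. Then $J+(y)$ is a $(V'+\CC y)$-ideal, and $h$ is a nonzerodivisor modulo it. It contains $F$, hence $U_a$, hence $g$. Since $y\notin V'$, this gives $g\in J$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $L$ be transversal to $\cA$, of dimension at least $2k$. Then $\bar F\neq0$, and restriction is a multiplicity-preserving bijection from the linear factors of $F$ to those of $\bar F$. A linear factor is proportional to a member of $\cA$ if and only if its restriction is proportional to a member of $\bar\cA$.
\end{lemma}

\begin{proof}
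Let $y\neq0$ lie in a flat of dimension at most $k$, and let $e=\ord_yF\geq0$. Apply Lemma~\ref{lem:cert} to $I=(y^{e+1})$, and write $U_a=gh$ as above. For each $\ell\in\cA$, the space $V'+\CC\ell$ lies in a flat of dimension at most $2k$, so restriction is injective on it. Therefore $\bar J$ is a $\bar V'$-ideal, $\bar g\notin\bar J$, and $\bar h$ is a nonzerodivisor modulo $\bar J$. Thus $\bar F\notin\bar J$. As $\bar y^{e+1}\in\bar J$, we get $\bar F\neq0$ and $\ord_{\bar y}\bar F=e$.

By Lemma~\ref{lem:span}, applied to $F$ and to $\bar F$, every linear factor of $F$ is such a $y$, and every linear factor of $\bar F$ is the restriction of such a $y$. Every member of $\cA$ is also such a $y$. Any two of these forms lie in a flat of dimension at most $2k$, so they are proportional if and only if their restrictions are.
\end{proof}

\section{Repeated Nonlinear Factors}\label{sec:nonlinear}

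Fix a subspace $V_0\subseteq E$, an integer $r\geq1$, and vectors $a(\ell)\in\CC^r$ for $\ell\in\cA$, with $a(\ell)=0$ when $\ell\in V_0$. For $x\in M$, define the linear map
\[
J(x):V_0^\perp\to\CC^r,\qquad v\mapsto\sum_{\ell\in\cA}\frac{\ell(v)}{\ell(x)}\,a(\ell).
\]
When the $a(\ell)$ are integer vectors, this is the logarithmic Jacobian of the $r$ functions $\prod_\ell\ell^{a_j(\ell)}$. The dot product below is the standard bilinear one.

\begin{theorem}\label{thm:submersion}
Suppose that for every nonzero $\mu\in\CC^r$, the set $\{\ell\in\cA:\mu\cdot a(\ell)\neq0\}$ has rank at least $4^r+(r+1)^3$ modulo $V_0$. Then for every nonlinear irreducible homogeneous polynomial $P$, the map $J(x)$ is surjective at a general point $x\in Z(P)$.
\end{theorem}

This may be compared with rank bounds for depth-3 identities \cite{KS09,SS13} and for pencils with completely reducible members \cite{PY08}. Those results concern relations that hold everywhere. Here the relation holds only on a hypersurface, whose degree is unbounded.

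\subsection{Sums of Reciprocals}

Let $\cR_r(\cA)$ be the set of rational functions $W$ that are, for some $e\geq0$, linear combinations of terms
\[
\ell_1^{-e_1}\cdots\ell_s^{-e_s},\qquad 0\leq s\leq r,\quad \ell_i\in\cA,\quad e_i\geq1,\quad \textstyle\sum_ie_i=e.
\]
A \emph{numerator} of $W$ is a polynomial of the form $WD$, where $D$ is a product of members of $\cA$.

For a subspace $V\subseteq E$, let $W_V$ be the sum of the terms all of whose forms lie in $V$. This is the coefficient of $\varepsilon^{-e}$ when the variables in $V$ are multiplied by $\varepsilon$, so it depends only on $W$. For $V\subseteq V'$ we have $(W_{V'})_V=W_V$. Moreover,
\begin{equation}\label{eq:initial}
W_V\neq0\quad\Longrightarrow\quad \nu_V(W)=-e\ \text{ and }\ \ini_VW=W_V.
\end{equation}

\begin{lemma}\label{lem:recip}
Let $0\neq W\in\cR_r(\cA)$.
\begin{enumerate}[(1)]
\item There is a flat $V$ of dimension at most $r$ with $W_V\neq0$.
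\item For every nonzero $y\in E$, there is a flat $V$ of dimension at most $r$ such that $\ord_yW_{V'}=\ord_yW$ for all subspaces $V'\supseteq V+\CC y$.
\item If a nonconstant homogeneous polynomial $P$ divides a numerator of $W$, then $P\in(V)$ for a flat $V$ of dimension at most $r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a nonzero $y\in E$, choose a decomposition $E=\CC y\oplus E''$. Let $\cA''$ consist of the nonzero projections of the members of $\cA$ to $E''$, up to scalars. Expand $W=\sum_jW^{(j)}y^j$ as a Laurent series. Expanding term by term shows that:
\begin{itemize}
\item $W^{(j)}\in\cR_r(\cA'')$ for all $j$;
\item $W^{(j)}\in\cR_{r-1}(\cA'')$ for $j<0$, since only terms with $y$ in the denominator contribute;
\item $(W_{\CC y\oplus V''})^{(j)}=(W^{(j)})_{V''}$ for every subspace $V''\subseteq E''$.
\end{itemize}
Let $j_0=\ord_yW$, so that $W^{(j_0)}$ is the first nonzero coefficient.

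For (1), use induction on $r$. If $W$ is constant, take $V=0$. Otherwise $W$ has negative degree, so it has a pole along some $y\in\cA$. Then $j_0<0$, and induction gives a flat $V''$ of dimension at most $r-1$ with $(W^{(j_0)})_{V''}\neq0$. Take $V=\CC y\oplus V''$.

For (2), apply (1) to $W^{(j_0)}$, and let $V$ be spanned by members of $\cA$ that project to a basis of the resulting flat. For $V'\supseteq V+\CC y$, the coefficient $(W_{V'})^{(j)}$ is zero for $j<j_0$ and nonzero for $j=j_0$.

For (3), again use induction on $r$. If $W$ is constant, then $P$ is divisible by a member of $\cA$. Otherwise choose a pole $y\in\cA$. If $y$ divides $P$, we are done. If not, $P|_{y=0}$ is nonconstant and divides the first nonzero coefficient of $WD$, which is a numerator of $W^{(j_0)}$ up to a scalar. By induction, $P|_{y=0}\in(V'')$ for a flat $V''$ of dimension at most $r$. Take $V=\CC y\oplus V''$.
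\end{proof}

We now show that a nonlinear factor of a numerator can be seen in boundedly many variables.

\begin{lemma}\label{lem:limit}
Let $0\neq W\in\cR_r(\cA)$, and let $P$ be a nonlinear irreducible factor of a numerator $N=WD$. Call $(V,Q)$ a \emph{limit of $P$} if $W_V\neq0$ and $Q\in\CC[V]$ is an irreducible factor of $\ini_VP$.
\begin{enumerate}[(1)]
\item If $(V,Q)$ is a limit and $V'\supseteq V$, then there is a limit $(V',Q')$ with $Q\mid\ini_VQ'$. If $Q'$ is linear, then it is proportional to $Q$.
\item There is a limit $(V,Q)$ with $Q$ nonlinear, $V\supseteq V_0$, and $\dim V/V_0\leq3r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $W_V\neq0$, then $\ini_VN=W_V\cdot\ini_VD$ by \eqref{eq:initial}. Since $\ini_VP$ divides this polynomial,
\begin{equation}\label{eq:split}
\text{every irreducible factor of $\ini_VP$ lies in $\CC[V]$ or in $\CC[V^c]$.}
\end{equation}

(1) We have $W_{V'}\neq0$. For every nonzero polynomial $H$, we have $\nu_V(\ini_{V'}H)\geq\nu_V(H)$. Equality holds for linear forms, and it holds for $W$ by \eqref{eq:initial}. By additivity it holds for $N$, and therefore for each factor of $N$. So $P$ has monomials whose degree in $V$ and degree in $V'$ are both minimal. The sum of the corresponding terms equals
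\[
\ini_V\ini_{V'}P=\ini_{V'}\ini_VP.
\]
The right side is divisible by $\ini_{V'}Q=Q$. Hence $Q\mid\ini_VQ'$ for some irreducible factor $Q'$ of $\ini_{V'}P$. This $Q'$ involves a variable of $V$, so $Q'\in\CC[V']$ by \eqref{eq:split} for $V'$. If $Q'$ is linear, then $\ini_VQ'$ is proportional to $Q\in\CC[V]$, which forces $Q'\in V$ and $Q'=\ini_VQ'$.

(2) By Lemma~\ref{lem:recip}(1) and (3), there is $V\supseteq V_0$ with $\dim V/V_0\leq2r+1$, $W_V\neq0$, and $\nu_V(P)>0$. By \eqref{eq:split}, there is a limit $(V,y)$. If $y$ is nonlinear, we are done. So assume that $y$ is linear.

By Lemma~\ref{lem:recip}(2), there is $V'\supseteq V$ with $\dim V'/V\leq r$ and $\ord_yW_{V'}=\ord_yW$. As $y\in V'$, we also have $\ord_y\ini_{V'}D=\ord_yD$. Thus
\[
\ord_y\ini_{V'}N=\ord_yN.
\]
Every factor $H$ of $N$ satisfies $\ord_y\ini_{V'}H\geq\ord_yH$, so additivity again forces equality for each factor. In particular, $y$ does not divide $\ini_{V'}P$. The limit $(V',Q')$ given by (1) therefore has $Q'$ nonlinear.
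\end{proof}

\subsection{Degenerating the Relations}

For a subspace $V\supseteq V_0$ and a point $x\in M$, consider the space of relations
\begin{equation}\label{eq:kernel}
K_V(x)=\Bigl\{\mu\in\CC^r:\ \sum_{\ell\in\cA\cap V}\bigl(\mu\cdot a(\ell)\bigr)\frac{\ell(v)}{\ell(x)}=0\ \text{ for all }v\in V_0^\perp\Bigr\}.
\end{equation}
Then $J(x)$ is surjective if and only if $K_E(x)=0$.

\begin{definition}
A \emph{pair} $(V,Q)$ consists of a subspace $V\supseteq V_0$ and a polynomial $Q\in\CC[V]$ that is either zero, or homogeneous, irreducible, and nonlinear. A pair $(V',Q')$ \emph{lies over} $(V,Q)$ if $V'\supseteq V$ and either $Q=Q'=0$, or both are nonzero and $Q\mid\ini_VQ'$.
\end{definition}

For any pair, $Z(Q)$ is irreducible and is not contained in a hyperplane. Let $\kappa(V,Q)$ be the minimum of $\dim K_V(x)$ over $Z(Q)\cap M$. On the dense open subset where this minimum is attained, the spaces $K_V(x)$ form a vector bundle. Let $C(V,Q)\subseteq\CC^r$ be the span of its fibers. The fibers over any dense open subset have the same span.

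\begin{lemma}\label{lem:monotone}
If $(V',Q')$ lies over $(V,Q)$, then $\kappa(V',Q')\leq\kappa(V,Q)$. If equality holds, then $C(V,Q)\subseteq C(V',Q')$.
\end{lemma}

\begin{proof}
Write $x=(z,w)$, with $z$ and $w$ the coordinates in $V$ and $V^c$. Put
\[
\widetilde Q(z,w,\varepsilon)=\varepsilon^{\deg_wQ'}\,Q'(z,w/\varepsilon),
\]
or $\widetilde Q=0$ if $Q'=0$. When $Q'\neq0$, homogeneity gives $\widetilde Q|_{\varepsilon=0}=\ini_VQ'\neq0$. In both cases, the part of $Z(\widetilde Q)$ with $\varepsilon\neq0$ is dense and is isomorphic to $Z(Q')\times\CC^*$. So $Z(\widetilde Q)$ is irreducible. It contains $Z(Q)\times\{0\}$.

Consider on $Z(\widetilde Q)$ the linear system defining $K_{V'}(z,w/\varepsilon)$. For $\ell\notin V$,
\[
\frac1{\ell(z,w/\varepsilon)}=\frac{\varepsilon}{\varepsilon\,\ell(z,0)+\ell(0,w)}.
\]
At a general point of $Z(Q)\times\{0\}$, this function is regular and vanishes. So the system is regular there and specializes to the system defining $K_V(z,w)$. The inequality follows from semicontinuity of rank. If equality holds, the solution spaces form a vector bundle near that point. They lie in $C(V',Q')$ on a dense open set, and hence also at $\varepsilon=0$.
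\end{proof}

From now on, assume the hypothesis of Theorem~\ref{thm:submersion}.

\begin{lemma}\label{lem:step}
Let $V\supseteq V_0$ satisfy $\dim V/V_0\leq(r+1)^3$, and let $C\subseteq\CC^r$ be a nonzero subspace. Then there is $V'\supseteq V$ with $\dim V'/V=r+1$ such that no pair $(V',Q')$ has $C(V',Q')=C$.
\end{lemma}

\begin{proof}
Let $\cA_C$ be the set of $\ell\in\cA$ for which $a(\ell)$ is not orthogonal to $C$. It has rank at least $4^r$ modulo $V$. Apply Theorem~\ref{thm:sg} to its image in $E/V$. We obtain $y_1,\dots,y_{r+1}\in\cA_C$, independent modulo $V$, such that every member of $\cA_C$ in
\[
V'=V+\CC y_1+\dots+\CC y_{r+1}
\]
lies in $V+\CC y_i$ for some $i$. Let $\cA_i$ be the set of members of $\cA_C$ in $(V+\CC y_i)\setminus V$. Each $\ell\in\cA_i$ is proportional to $y_i+z_\ell$ for some $z_\ell\in V$, and for fixed $i$ these $z_\ell$ are distinct.

Suppose $C(V',Q')=C$, and let $\KK$ be the function field of $Z(Q')$. Consider the system \eqref{eq:kernel} for $V'$ over $\KK$. Its solution space lies in $C\otimes\KK$. It is not orthogonal to any $a(y_i)$, because its fibers span $C$. So there is a solution $\mu\in\KK^r$ with $\mu\cdot a(y_i)\neq0$ for all $i$. Scale it so that one coordinate equals $1$. The subfield $\KK_0\subseteq\KK$ generated over $\CC$ by $V$ and the coordinates of $\mu$ then has transcendence degree at most
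\[
\dim V+r-1=\dim V'-2.
\]

Fix $i$, and choose $v\in V^\perp\subseteq V_0^\perp$ with $y_i(v)=1$ and $y_j(v)=0$ for $j\neq i$. In \eqref{eq:kernel}, the forms outside $\cA_C$ have $\mu\cdot a(\ell)=0$, and the remaining forms outside $\cA_i$ have $\ell(v)=0$. So $y_i\in\KK$ is a zero of
\[
\sum_{\ell\in\cA_i}\frac{\mu\cdot a(\ell)}{T+z_\ell}\in\KK_0(T).
\]
The $z_\ell$ remain distinct in $\KK$, since $Z(Q')$ is not contained in a hyperplane. This rational function is therefore nonzero: its residue at $T=0$ is $\mu\cdot a(y_i)$. Hence every $y_i$ is algebraic over $\KK_0$.

But the subfield of $\KK$ generated by $V'$ is the fraction field of $\CC[V']/(Q')$, which has transcendence degree at least $\dim V'-1$. This is a contradiction.
\end{proof}

Call a family of pairs \emph{persistent} if all its members have $\kappa\geq1$ and, for every member $(V,Q)$ and every $V'\supseteq V$, some member $(V',Q')$ lies over $(V,Q)$.

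\begin{lemma}\label{lem:persistent}
A persistent family has no member $(V,Q)$ with $\dim V/V_0\leq3r+1$.
\end{lemma}

\begin{proof}
Start from such a member. Apply Lemma~\ref{lem:step} with $C=C(V,Q)$, pass to a member $(V',Q')$ lying over $(V,Q)$, and repeat. We can perform $r^2$ steps, because
\[
3r+1+(r^2-1)(r+1)\leq(r+1)^3.
\]
Each step changes $C$. By Lemma~\ref{lem:monotone}, either $\kappa$ decreases, or $\kappa$ is unchanged and $\dim C$ increases. So we obtain $r^2+1$ distinct values of $(\kappa,\dim C)$ in $\{1,\dots,r\}^2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:submersion}]
First suppose $\kappa(E,0)\geq1$. By Lemma~\ref{lem:monotone}, the pairs $(V,0)$ form a persistent family. It contains $(V_0,0)$, contrary to Lemma~\ref{lem:persistent}. So $J(x)$ is surjective for general $x\in\CC^n$, and there are $v_1,\dots,v_r\in V_0^\perp$ with
\[
W=\det\bigl(J(x)v_1,\dots,J(x)v_r\bigr)\neq0.
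\]
By multilinearity of the determinant, $W\in\cR_r(\cA)$.

Now suppose $\kappa(E,P)\geq1$. Then $W$ vanishes on $Z(P)\cap M$, so $P$ divides a numerator of $W$. Consider all limits $(V,Q)$ of $P$ with $V\supseteq V_0$ and $Q$ nonlinear. The pair $(E,P)$ lies over each of them, so they have $\kappa\geq1$ by Lemma~\ref{lem:monotone}. By Lemma~\ref{lem:limit}(1), they form a persistent family. Lemma~\ref{lem:limit}(2) now contradicts Lemma~\ref{lem:persistent}. Hence $\kappa(E,P)=0$.
\end{proof}

\section{Counting Irreducible Components}\label{sec:count}

We use bounded, algebraically constructible complexes of sheaves of $\CC$-vector spaces; see \cite{Dim04}. Write $H_c^q$ for hypercohomology with compact supports and $\mathcal{H}^q$ for cohomology sheaves. The following lemma belongs to the theory of the Mellin transform \cite{GL96}. We give a direct proof of the form we need.

\begin{lemma}\label{lem:mellin}
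Let $\cK$ be a constructible complex on $T=(\CC^*)^\rho$. Suppose $H_c^q(T,\cK\otimes\cL)=0$ for all $q\geq q_0$ and all local systems $\cL$ of rank one. Then $\mathcal{H}^q(\cK)=0$ for all $q\geq q_0$.
\end{lemma}

\begin{proof}
First let $\rho=1$. Let $\cF=\mathcal{H}^t(\cK)$ be the highest nonzero cohomology sheaf, and suppose $t\geq q_0$. Choose a finite set $S$ outside which all cohomology sheaves are locally constant. Consider the spectral sequence
\[
E_2^{p,q}=H_c^p\bigl(\CC^*,\mathcal{H}^q(\cK)\otimes\cL\bigr)\ \Longrightarrow\ H_c^{p+q}(\CC^*,\cK\otimes\cL).
\]
Only $p=0,1,2$ occur, so the only differentials are $E_2^{0,q}\to E_2^{2,q-1}$. The term $E_2^{2,q}$ is the space of coinvariants of the monodromy of $\mathcal{H}^q(\cK)\otimes\cL$ on $\CC^*\setminus S$. Only finitely many characters occur as quotients of a finite-dimensional representation. So for all but finitely many $\cL$, every $E_2^{2,q}$ vanishes and the sequence degenerates. For such $\cL$, the hypothesis gives $H_c^p(\CC^*,\cF\otimes\cL)=0$ for all $p$.

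The case $p=0$ says that $\cF$ has no nonzero section with finite support. Hence, for $s\in S$, the stalk $\cF_s$ injects into a nearby stalk. Let $h$ be the generic rank of $\cF$. Taking Euler characteristics gives
\[
0=h\cdot\chi(\CC^*\setminus S)+\sum_{s\in S}\dim\cF_s=\sum_{s\in S}(\dim\cF_s-h).
\]
So all these injections are bijections, and $\cF$ is a nonzero local system on $\CC^*$. Now choose $\cL$ whose monodromy is the inverse of an eigenvalue of the monodromy of $\cF$. Then $E_2^{2,t}\neq0$, and it survives because $E_2^{0,t+1}=0$. This contradicts the hypothesis in degree $t+2$.

For $\rho>1$, write $T=T'\times\CC^*$, and let $\pi$ be the second projection. For each rank-one local system $\cL'$ on $T'$, the projection formula shows that $R\pi_!(\cK\otimes\cL')$ satisfies the hypothesis on $\CC^*$. By the first case and proper base change,
\[
H_c^q(T'\times\{s\},\cK\otimes\cL')=0\qquad\text{for all $s\in\CC^*$ and $q\geq q_0$.}
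\]
Apply induction to the restriction of $\cK$ to each $T'\times\{s\}$.
\end{proof}

\begin{theorem}\label{thm:count}
Let $\psi:M\to T=(\CC^*)^\rho$ be a morphism, and let $G$ be a regular function on $T$. Let $L$ be transversal to $\cA$, of dimension $m\geq2\rho+2$. Suppose $G\circ\psi$ is not identically zero on $M\cap L$. Then its zero sets in $M$ and in $M\cap L$ have the same number of irreducible components.
\end{theorem}

\begin{proof}
Let $N=M\cap L$ and $c=n-m$. Let $i:N\to M$ and $j:M\setminus N\to M$ be the inclusions. Since $N$ is smooth of codimension $c$, there is a Gysin triangle
\begin{equation}\label{eq:gysin}
i_*\CC_N[-2c]\longrightarrow\CC_M\longrightarrow Rj_*\CC_{M\setminus N}\xrightarrow{\ +1\ }.
\end{equation}
Put $\cK=R\psi_!Rj_*\CC_{M\setminus N}$.

Let $\cL$ be a rank-one local system on $T$. Tensor \eqref{eq:gysin} with $\psi^*\cL$ and apply $H_c^q$. By Poincar\'e duality, the first arrow becomes the map
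\[
H_{2n-q}(N;\psi^*\cL)\longrightarrow H_{2n-q}(M;\psi^*\cL)
\]
induced by inclusion. By the projection formula, the third term becomes $H_c^q(T,\cK\otimes\cL)$. Theorem~\ref{thm:lef} shows that this term vanishes for $2n-q\leq m-1$. So Lemma~\ref{lem:mellin} gives $\mathcal{H}^q(\cK)=0$ for $q>2n-m$.

Let $\Sigma=Z(G)\subseteq T$, which has dimension at most $\rho-1$. Then $H_c^q(\Sigma,\cK)=0$ for $q>2n-m+2(\rho-1)$, and in particular for $q\geq2n-3$. Apply $R\psi_!$ to \eqref{eq:gysin} and restrict to $\Sigma$. Proper base change and the long exact sequence give
\[
H_c^{2m-2}\bigl(N\cap\psi^{-1}(\Sigma),\CC\bigr)\cong H_c^{2n-2}\bigl(\psi^{-1}(\Sigma),\CC\bigr).
\]
The two varieties, if nonempty, have pure dimensions $m-1$ and $n-1$. So the dimensions of these groups are their numbers of irreducible components.
\end{proof}

\section{Factorization via Restriction}\label{sec:main}

\subsection{Proof of the Main Theorem}

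\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Lemma~\ref{lem:linear} handles the linear factors and shows that $\bar F\neq0$. Let $P_1,\dots,P_t$ be the distinct nonlinear irreducible factors of $F$. Since the linear factors of $F$ account for those of $\bar F$ with their full multiplicities, no $\bar P_i$ has a linear factor. So the irreducible factors of
\[
H=\bar P_1\cdots\bar P_t
\]
are exactly the nonlinear irreducible factors of $\bar F$. Each $\bar P_i$ is nonconstant. It therefore suffices to show that $H$ is squarefree and has exactly $t$ irreducible factors.

\paragraph{Step 1: Absorbing products of small rank.}
This step is similar to the clustering in \cite{KarS09} and to the nucleus in \cite{SS13}. Let $\Gamma\subseteq\ZZ^{\cA}$ be the lattice generated by the exponent vectors of the ratios $U_a/U_1$. Its rank is at most $k-1$. For a flat $V_0$, let $\Gamma(V_0)$ be its projection to the coordinates $\ell\notin V_0$.

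Start with $V_0=0$. While $\Gamma(V_0)$ has a nonzero element whose support has rank less than $R_k$ modulo $V_0$, add that support to $V_0$. Each round lowers the rank of $\Gamma(V_0)$. So the process ends with $p:=\dim V_0\leq(k-1)R_k$.

Choose a basis $z_1,\dots,z_p\in\cA$ of $V_0$ and a basis $\gamma_1,\dots,\gamma_r$ of $\Gamma(V_0)$, where $r\leq k-1$. Define
\[
u_j=\prod_{\ell\in\cA\setminus V_0}\ell^{\gamma_j(\ell)},\qquad
\psi=(z_1,\dots,z_p,u_1,\dots,u_r):M\to T=(\CC^*)^{p+r}.
\]
Each $U_a/U_1$ is a scalar times a Laurent monomial in the $u_j$ and the members of $\cA\cap V_0$. The latter are linear combinations of the $z_i$. Clearing their denominators gives
\[
F=U\cdot(G\circ\psi),
\]
where $U$ is a unit on $M$ and $G$ is a nonzero regular function on $T$.

\paragraph{Step 2: The polynomial $H$ is squarefree.}
Let $Q$ be a nonlinear irreducible factor of $\bar F$. We claim that the restriction $\bar\psi$ of $\psi$ to $M\cap L$ is a submersion at a general point of $Z(Q)$. The forms $\bar z_i$ are independent, so the claim is clear if $r=0$.

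Suppose $r\geq1$. Put $a(\ell)=(\gamma_1(\ell),\dots,\gamma_r(\ell))$ for $\ell\notin V_0$, and $a(\ell)=0$ otherwise. Any nonzero $\mu\in\CC^r$ can be written as $\sum_s\theta_s\mu_s$, with the $\theta_s\in\CC$ linearly independent over $\QQ$ and the $\mu_s\in\ZZ^r$ nonzero. Then $\mu_1\cdot a(\ell)\neq0$ implies $\mu\cdot a(\ell)\neq0$. By Step~1, the set $\{\ell:\mu\cdot a(\ell)\neq0\}$ has rank at least $R_k\geq4^r+(r+1)^3$ modulo $V_0$. Since $m\geq p+R_k$, its restriction has rank at least $R_k$ modulo $\bar V_0$.

So Theorem~\ref{thm:submersion} applies on $L$. At a general point of $Z(Q)$, the differentials $d\log\bar u_j$ are independent on the common kernel of the $d\bar z_i$. This proves the claim.

Let $G_0$ be the product of the distinct irreducible factors of $G$ in the coordinate ring of $T$. The preimage of a reduced scheme under a smooth morphism is reduced. By the claim, $Q^2$ does not divide $G_0\circ\bar\psi$ in the coordinate ring of $M\cap L$. On the other hand, $G_0\circ\psi$ vanishes on $Z(F)\cap M$, so it is divisible by $P_1\cdots P_t$ in the coordinate ring of $M$. Hence $H$ divides $G_0\circ\bar\psi$, and $Q^2\nmid H$.

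\paragraph{Step 3: Counting the factors of $H$.}
We have $2(p+r)+2\leq2(k-1)(R_k+1)+2\leq m$. By Theorem~\ref{thm:count}, $Z(F)\cap M$ and $Z(\bar F)\cap M$ have equally many irreducible components. The components that come from linear factors correspond bijectively by Lemma~\ref{lem:linear}. So $\bar F$ has exactly $t$ nonlinear irreducible factors, and so does $H$.
\end{proof}

\subsection{The Algorithm}\label{sec:algorithm}

We use the subspaces of Gabizon and Raz \cite{GR08}. For $n\geq m$ and an integer $\alpha\geq2$, let $L_\alpha$ be the span of the $m$ independent vectors $(\alpha^j,\alpha^{2j},\dots,\alpha^{nj})$, $1\leq j\leq m$.

\begin{lemma}[\cite{GR08}]\label{lem:gr}
The subspace $L_\alpha$ is transversal to $\cA$ for all but at most $nm^2(|\cA|+1)^m$ integers $\alpha\geq2$.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_s\in\cA$ be independent, with $s\leq m$, and put $p_i(\xi)=\ell_i(\xi,\xi^2,\dots,\xi^n)$. The forms remain independent on $L_\alpha$ whenever $\det(p_i(\alpha^j))_{i,j\leq s}\neq0$. This determinant has degree at most $nm^2$ in $\alpha$. After row operations, the $p_i$ have distinct degrees. By the rearrangement inequality, a unique permutation then contributes the highest power of $\alpha$, so the determinant is a nonzero polynomial. There are at most $(|\cA|+1)^m$ sets to consider.
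\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $m=m_k$. By adding dummy variables, which are set to zero in the output, we may assume $n\geq m$.

\paragraph{Step 1: Homogenization.}
Let $\widehat F=X_0^{d+1}F(X/X_0)$. It is a sum of at most $k$ products of $d+1$ linear forms. It equals $\sum_{j\leq d}X_0^{d+1-j}F_j(X)$, where the homogeneous components $F_j$ of $F$ are linear combinations of $F(\lambda X)$ for $\lambda=0,\dots,d$. So $\widehat F$ has a division-free circuit of polynomial size with oracle gates for $F$.

The irreducible factors of $\widehat F$ are $X_0$ and the homogenizations of those of $F$, the latter with unchanged multiplicities. Below we find a subspace that preserves the factorization pattern of $\widehat F$, so the factor $X_0$ can be recognized by its restriction. We discard it and set $X_0=1$ in the others. Renaming, we may thus assume that $F$ is as in Theorem~\ref{thm:geom}, with $|\cA|\leq kd$.

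\paragraph{Step 2: Selecting a subspace.}
For $2\leq\alpha\leq nm^2(kd+1)^m+2$, interpolate $F|_{L_\alpha}$. If it is nonzero, factor it over $\QQ$ using Theorem~\ref{thm:dense}. Keep the subspaces with the fewest irreducible factors, counted with multiplicity. Among these, select one, $L$, with the most distinct irreducible factors.

We claim that $L$ preserves the factorization pattern over $\QQ$. By Lemma~\ref{lem:gr} and Theorem~\ref{thm:geom}, some candidate preserves it over $\CC$. That candidate is defined over $\QQ$, so restriction commutes with the Galois action on the absolutely irreducible factors. It therefore preserves the pattern over $\QQ$ too.

For any candidate with $F|_{L_\alpha}\neq0$, the number of factors counted with multiplicity is at least that of $F$. Equality holds exactly when all factors stay irreducible. In that case the number of distinct factors is at most that of $F$, with equality exactly when they stay distinct. The claim follows.

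We now know the multiplicities $e_i$ and the restrictions $\bar P_i$ in the factorization $F=c\prod_iP_i^{e_i}$ over $\QQ$.

\paragraph{Step 3: Lifting.}
This step is standard \cite{Kal89,KT90}. Let $H=\prod_i\bar P_i$, which is squarefree. Find rational $p,v\in L$ such that $H(p)H(v)\neq0$ and $H(p+Tv)\in\QQ[T]$ is squarefree. These conditions ask that a nonzero polynomial of degree $O(d^2)$ in $2m$ variables not vanish, so a grid search succeeds. Then
\[
\Phi:=\frac{F(p+Tv+\varepsilon X)}{F(v)}=\prod_i\Phi_i,\qquad\text{where}\quad
\Phi_i=\left(\frac{P_i(p+Tv+\varepsilon X)}{P_i(v)}\right)^{e_i}.
\]
The $\Phi_i$ are monic in $T$. The polynomials $\varphi_i=\Phi_i|_{\varepsilon=0}\in\QQ[T]$ are known and pairwise coprime. Interpolation gives oracle circuits for the coefficients of $\Phi$ with respect to $(T,\varepsilon)$.

Let $j\geq1$, and suppose we have gates for the coefficients of the truncations $\Phi_i^{<j}$ of the $\Phi_i$ modulo $\varepsilon^j$. The coefficients $\Delta_i$ of $\varepsilon^j$ in the $\Phi_i$ satisfy $\deg_T\Delta_i<\deg\varphi_i$ and
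\[
\sum_i\Delta_i\prod_{i'\neq i}\varphi_{i'}=[\varepsilon^j]\Bigl(\Phi-\prod_i\Phi_i^{<j}\Bigr).
\]
By coprimality, this linear system has an invertible rational matrix, which does not depend on $j$ or $X$. So each of the $d$ rounds adds $d^{O(1)}$ gates, and we obtain all the $\Phi_i$.

Finally, $\Phi_i|_{T=0}/\varphi_i(0)$ has constant term $1$ as a polynomial in $\varepsilon$. The binomial series, truncated at degree $d$, computes its $e_i$-th root $P_i(p+\varepsilon X)/P_i(p)$. The coefficient of $\varepsilon^{\deg P_i}$ in this root is $P_i(X)/P_i(p)$, which is the required factor.

The circuits have size $(nd)^{O(1)}$. There are $(nkd)^{O(m)}$ candidates and grid points, and the query points have polynomial bit length. The total time is $(nkd)^{O(m)}b^{O(1)}=(nd)^{2^{O(k)}}b^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gcd}]
Homogenize $F_1$ and $F_2$ as in Step~1, and apply Steps~2 and~3 to $\widehat F_1\widehat F_2$, which has top fan-in at most $k^2$. The selected subspace $L$ preserves its factorization pattern. So the multiplicity of each irreducible factor in $\widehat F_1$ and in $\widehat F_2$ can be read from their restrictions to $L$. After discarding $X_0$, these multiplicities determine divisibility and the gcd.
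\end{proof}

\end{document}
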